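\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\co}{\mathcal O}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fd}{\mathfrak d}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\zz}{\frac{\zeta'(-1)}{\zeta(-1)}}
\newcommand{\lz}{\frac{L'(-1,\chi)}{L(-1,\chi)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
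\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Heights of Teichm\"uller curves]{Heights of Teichm\"uller curves and special values of Selberg zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free subgroup of finite index in a Veech group with real quadratic trace field. We determine the derivative at $s=1$ of the Selberg zeta function of $\Gamma$, up to an algebraic factor. The formula involves periods of $\Gamma\backslash\HH$, a Lyapunov exponent, and the logarithmic derivatives at $s=-1$ of the Riemann zeta function and a quadratic Dirichlet $L$-function. These groups are not arithmetic, and in general they are not commensurable with triangle groups.

The proof rests on an exact formula for the arithmetic self-intersection of the bundle of eigenforms on an arbitrary curve in a Hilbert modular surface.
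\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we evaluate the arithmetic self-intersection of the hyperbolic canonical bundle, and the leading term at $s=1$ of the Selberg zeta function, for infinitely many commensurability classes of non-arithmetic Fuchsian groups that contain no triangle group.

To our knowledge, closed formulas for these invariants have been found in only two situations, up to commensurability. The first is that of modular curves and Shimura curves \cite{Kuhn, KRY, Yuan, Fr, FP}, and the second is that of triangle groups \cite{AB, Kalvin}. We treat Teichm\"uller curves with quadratic trace field. Such a curve has no Hecke operators of its own. It lies in a Hilbert modular surface, however, and the Hecke operators of the surface turn out to be enough.

\subsection{Veech groups}

Fix a real quadratic field $F\subset\R$. Write $\co$ for its ring of integers, $D$ for its discriminant, $\chi$ for its Dirichlet character, and $x\mapsto x'$ for its nontrivial automorphism. We regard $\Qb$ as a subfield of $\C$.

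By a \emph{Veech group} we mean a lattice in $\mathrm{PSL}_2(\R)$ that is the group of derivatives of the affine automorphisms of a translation surface. The quotient of the upper half-plane $\HH$ by a Veech group is a \emph{Teichm\"uller curve}. It is defined over $\Qb$, together with its map to the moduli space of curves \cite{Mo1, Mc2}.

Suppose that the trace field is $F$. By theorems of McMullen \cite{Mc1} in genus two and M\"oller \cite{Mo1} in general, the Jacobians along the curve have a two-dimensional isogeny factor with real multiplication by $F$. The Hodge bundle of this factor is a sum of two eigenbundles $\lambda_1\oplus\lambda_2$, where $\lambda_1$ is spanned by the differential defining the translation surface. The rational number
\[
\rho=\deg(\lambda_2)/\deg(\lambda_1)
\]
is a Lyapunov exponent of the Teichm\"uller flow \cite{BM}.

The basic examples are the components of the Weierstrass curves $W_D$ of Calta \cite{Calta} and McMullen \cite{Mc1}, which parametrize eigenforms with a double zero in genus two. For these $\rho=1/3$, by \cite{Bain}. The Prym curves in genus three and four have $\rho=1/5$ and $\rho=1/7$, by \cite{Mo2}.

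\subsection{The Selberg zeta function}

Let $\Gamma$ be a torsion-free subgroup of finite index in such a Veech group. Then $Y=\Gamma\backslash\HH$ is the complement of $n$ cusps in a projective curve $\overline Y$ over $\Qb$ of genus $g$. The Selberg zeta function
\[
Z_\Gamma(s)=\prod_{\gamma}\prod_{k\ge0}\big(1-e^{-(s+k)\,\mathrm{length}(\gamma)}\big),
\]
in which $\gamma$ runs over the primitive hyperbolic conjugacy classes, continues meromorphically and has a simple zero at $s=1$.

We need two kinds of periods. For a basis $\alpha_1,\dots,\alpha_g$ of the regular differentials on $\overline Y$ over $\Qb$, set
\[
\Omega_\Gamma=\det\Big(i\int_{Y}\alpha_j\wedge\overline{\alpha}_k\Big).
\]
For a cusp $P$, conjugate $\Gamma$ so that the stabilizer of $P$ is generated by $\tau\mapsto\tau+1$, and put $q=e^{2\pi i\tau}$. Choose a local parameter $t$ at $P$ defined over $\Qb$, and set
\[
r_P=|(dt/dq)(P)|.
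\]
Both $\Omega_\Gamma$ and $r_P$ are well defined up to algebraic factors. The number $\log r_P$ is an $F$-linear combination of logarithms of algebraic numbers; see Remark \ref{rem:cusp}.

\subsection{Heights}

Now let $A\to W$ be any family of abelian surfaces with an action of $\co$, over a curve defined over $\Qb$. The eigenbundles $\lambda_1$ and $\lambda_2$ have degrees $d_1$ and $d_2$. A semi-abelian model of $A$ gives $\lambda_1$ an integral structure, and integration over the fibers gives it a metric with logarithmic singularities. We denote the arithmetic self-intersection of this metrized line bundle by $h(W)$. The normalizations are fixed in \S\ref{ss:eigen}.

\subsection{The main results}

Write $x\sim y$ if $x/y\in\Qb^\times$. Our first result is proved below as Theorem \ref{thm:selberg}.

\begin{bigtheorem}\label{thm:A}
Let $\Gamma$ be a torsion-free subgroup of finite index in a Veech group with trace field $F$. Then
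\[
Z_\Gamma'(1)\sim\pi^{1-2g}\,\Omega_\Gamma\prod_P r_P^{1/6}\cdot
\exp\Big(-\frac{2g-2+n}{6}\,\beta\Big),
\]
where
\[
\beta=(1+\rho)\zz+(1-\rho)\lz.
\]
\end{bigtheorem}

It is deduced from the following equality of real numbers, which is Theorem \ref{thm:height}.

\begin{bigtheorem}\label{thm:B}
Every family $A\to W$ of abelian surfaces with an action of $\co$ satisfies
\[
h(W)=-\frac{d_1}{2}\,(1+\log D)-\frac{d_1+d_2}{2}\cdot\zz-\frac{d_1-d_2}{2}\cdot\lz.
\]
In particular, each component $W$ of the Weierstrass curve $W_D$ satisfies
\[
\frac{h(W)}{d_1}=-\frac12-\frac12\log D-\frac23\cdot\zz-\frac13\cdot\lz.
\]
\end{bigtheorem}

\begin{remark}
Up to logarithms of primes dividing $D$, Theorem \ref{thm:B} is what the conjectures of Maillot and R\"ossler \cite{MR} predict. Their approach, through equivariant Riemann--Roch theorems, is designed for families without degenerate fibers, whereas a Teichm\"uller curve always has cusps. Our proof is different, and it includes both the cusps and the ramified primes.
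\end{remark}

\begin{remark}
On the way we compute the arithmetic volume of the Hilbert modular surface of every real quadratic field (Theorem \ref{thm:volume}). For prime $D$ this is a theorem of Bruinier, Burgos Gil and K\"uhn \cite{BBK}, whose method we follow. For general $D$ it was known up to logarithms of bad primes by work of H\"ormann \cite{Hor}.
\end{remark}

\begin{remark}
The curve $W_5$ is uniformized by the triangle group of type $(2,5,\infty)$, so it is also covered by the Hurwitz zeta formula of Andreasson and Berman \cite[Theorem 1.1]{AB}. This gives an independent check. In their normalized height, as in our $h(W_5)/d_1$, the derivatives of $L$-functions contribute $8\zeta'(-1)+\frac56L'(-1,\chi)$.
\end{remark}

\begin{remark}
We do not determine the algebraic factor in Theorem \ref{thm:A}, which would require knowledge of the stable reduction of $Y$. Nor do we treat trace fields of higher degree, as the argument uses the fact that a curve in a surface is a divisor. Every non-arithmetic Veech group listed in the survey \cite{Mc3} either has quadratic trace field or is commensurable with a triangle group.
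\end{remark}

The paper is organized in the following way.

In \S\ref{s:families} we define $h(W)$ and prove two local facts about it. The height is unchanged by isogenies of split prime degree, and it changes by an explicit multiple of $\log D$ if $\lambda_1$ is viewed as a quotient of the Hodge bundle instead of a subbundle.

In \S\ref{s:surface} we pass to the Hilbert modular surface. The Chern form of $\lambda_1$ has square zero. As a result no Green function enters into the height of a curve, and the height depends only on the cohomology class of that curve. The Hecke translates of the curve all have the same normalized height, and they equidistribute. It follows that $h(W)=ad_1+bd_2$ for two constants $a$ and $b$. The same argument applies at a single archimedean place, which is why Theorem \ref{thm:A} involves no product over Galois conjugates.

In \S\ref{s:volume} we find two linear equations for $a$ and $b$. One comes from the diagonal modular curve, and the other from the arithmetic volume of the surface.

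In \S\ref{s:teich} we specialize to Teichm\"uller curves, and apply the Riemann--Roch theorem of Freixas i Montplet \cite{Fr}.

\section{Families with real multiplication}\label{s:families}

\subsection{Metrized line bundles}\label{ss:metrized}

Let $S$ be a smooth projective variety over $\Qb$ of dimension $m\le2$, with a normal crossing divisor $B$. A \emph{metrized line bundle} $\widehat L$ will mean a $\Q$-line bundle on a projective flat model of $S$ over some ring of integers $\co_K$, together with a metric at each embedding $\sigma\colon K\to\C$. The metrics are smooth away from $B$ and good along $B$, in the sense of Mumford \cite{Mum}.

We use the intersection numbers $\widehat L_0\cdots\widehat L_m$ of K\"uhn \cite{Kuhn} and Burgos Gil--Kramer--K\"uhn \cite[\S7]{BKK}, always divided by $[K:\Q]$. They are symmetric and multilinear, and they satisfy the projection formula. If $s$ is a rational section of $L_0$ whose divisor contains no component of $B$, then
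\begin{equation}\label{induction}
\widehat L_0\cdots\widehat L_m=(\widehat L_1\cdots\widehat L_m\mid\dv\, s)
-\frac1{[K:\Q]}\sum_\sigma\int_{S_\sigma}\log\|s\|\,\prod_{j=1}^m c_1(\widehat L_j).
\end{equation}
A horizontal component of $\dv\,s$ contributes the intersection number on its normalization. A vertical component above $\mathfrak p$ contributes a geometric degree, weighted by $\log\mathrm N(\mathfrak p)/[K:\Q]$. The model need not be regular, because passing from smooth metrics to good ones affects only the archimedean terms.

There is also a local version. Let $\LL=\log|\Qb^\times|$, a $\Q$-subspace of $\R$. Choose rational sections $s_j$ of $L_j$ over $\Qb$ in general position, and use the given embedding $\Qb\subset\C$ to define
\[
[L_0,\dots,L_m]=-\log\|\langle s_0,\dots,s_m\rangle\|\in\R/\LL.
\]
Here $\langle s_0,\dots,s_m\rangle$ is the Deligne symbol, so the right side is the archimedean intersection number of the divisors of the $s_j$. Its class does not depend on the sections. It satisfies \eqref{induction} with only one embedding and no vertical terms. Modulo $\LL$, the number $\widehat L_0\cdots\widehat L_m$ is the average of the local symbols on the conjugates $S_\sigma$.

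\subsection{The eigenbundles}\label{ss:eigen}

By a \emph{family} we mean an abelian scheme $A\to W$ of relative dimension two over a smooth connected curve over $\Qb$, with an action $\iota$ of $\co$. Its bundle of invariant differentials is $H=\lambda_1\oplus\lambda_2$, where $x\in\co$ acts on $\lambda_1$ as $x$ and on $\lambda_2$ as $x'$. The \emph{conjugate family} is obtained by composing $\iota$ with $x\mapsto x'$. This exchanges the two summands.

After replacing $W$ by a finite cover, $A$ extends to a semi-abelian scheme over a regular projective arithmetic surface $\mathcal W$ over some $\co_K$ with $F\subset K$; see \cite[Lemme 1.6]{De}. Homomorphisms extend as well \cite[I.2.7]{FC}. In particular $H$ extends to $\mathcal W$ with its action of $\co$. After blowing up, we may assume that $\lambda_1$ and $\lambda_2$ extend to subbundles of $H$. Set
\[
\mu_1=H/\lambda_2,\qquad\mu_2=H/\lambda_1,\qquad
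\omega=\det H=\lambda_1\otimes\mu_2=\lambda_2\otimes\mu_1.
\]
On the generic fiber $\mu_j=\lambda_j$.

Choose an $\co$-linear polarization. If $\eta$ is its Chern form on a complex fiber $A_w$, and $\delta=\frac12\int_{A_w}\eta^2$, we metrize $H$ by
\begin{equation}\label{metric}
\|s\|^2=\frac{1}{2\pi\sqrt\delta}\int_{A_w}i\,s\wedge\overline s\wedge\eta .
\end{equation}
The two eigenlines are orthogonal, and the induced metric on $\omega$ is the Faltings metric $\|s\|^2=(2\pi)^{-2}|\int s\wedge\overline s|$.

\begin{definition}
The invariants of the family are
\[
d_j=\deg\lambda_j,\qquad h(W)=\widehat\lambda_1^2,\qquad
\widetilde h(W)=\widehat\mu_1^2,\qquad h_\infty(W)=[\lambda_1,\lambda_1]\in\R/\LL,
\]
each divided by the degree of the finite cover chosen above.
\end{definition}

By the projection formula these do not depend on the cover or the model. They do not depend on the polarization either. Indeed, changing it by a totally positive $x\in F$ multiplies $\|\cdot\|^2$ on $\lambda_1$ at the embedding $\sigma$ by $\sigma(x'/x)^{1/2}$. These numbers are algebraic, and their product is $1$.

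\subsection{Isogenies}

Let $\fl\subset\co$ be a prime above a split rational prime $\ell$. An \emph{$\fl$-isogeny} is an $\co$-linear isogeny of degree $\ell$ whose kernel is killed by $\fl$.

\begin{proposition}\label{prop:isogeny}
If $\phi\colon A\to A^\flat$ is an $\fl$-isogeny of families over $W$, then the two families have the same invariants $d_1$, $d_2$, $h$, and $h_\infty$.
\end{proposition}

\begin{proof}
Give $A$ the pullback of a polarization of $A^\flat$. Then $\phi^*$ is an isomorphism on the eigenbundles in characteristic zero, including at the cusps, and $\|\phi^*s\|^2=\sqrt\ell\,\|s\|^2$. This proves the claim for $d_1$, $d_2$, and $h_\infty$.

Choose a model $\mathcal W$ that works for both families, and abbreviate $\lambda=\lambda_1$. Let $V$ be the divisor of $\phi^*\colon\lambda^\flat\to\lambda$. Similarly, let $V'$ be the divisor defined by the complementary isogeny $A^\flat\to A/A[\fl]$. Both are effective, and $V+V'$ is the divisor of the ideal $\fl\co_K$. This ideal has normalized degree $\frac12\log\ell$, while $\phi^*$ multiplies norms by $\ell^{1/4}$. Hence $\widehat\lambda-\widehat\lambda^\flat$ is numerically equivalent to $\frac12(V-V')$, and
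\begin{equation}\label{difference}
\widehat\lambda^2-(\widehat\lambda^\flat)^2=\tfrac12(\lambda+\lambda^\flat)\cdot(V-V').
\end{equation}

On the scheme $V$ we have $\ell=0$. The $\fl$-parts $G$ and $G^\flat$ of the formal groups of $A$ and $A^\flat$ over $V$ have dimension one, with cotangent lines $\lambda$ and $\lambda^\flat$. The map $G\to G^\flat$ has derivative zero, so it factors through the Frobenius $G\to G^{(\ell)}$. Its kernel has order at most $\ell$ in every fiber, so the remaining map $G^{(\ell)}\to G^\flat$ is an isomorphism. Thus $\lambda^\flat\cong\lambda^{\otimes\ell}$ on $V$. In the same way $\lambda\cong(\lambda^\flat)^{\otimes\ell}$ on $V'$.

Put $x=\lambda\cdot V$ and $y=\lambda^\flat\cdot V'$. As $\lambda$ and $\lambda^\flat$ have the same generic degree, they have the same degree on $V+V'$. This says that $x+\ell y=\ell x+y$, so $x=y$. The right side of \eqref{difference} is $\frac12(\ell+1)(x-y)=0$.
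\end{proof}

\subsection{The ramified primes}

Fix $\theta$ with $\co=\Z[\theta]$ and $\theta-\theta'=\sqrt D$, and let $\fd=\sqrt D\,\co$.

\begin{proposition}\label{prop:ramified}
Every family satisfies
\[
\widetilde h(W)=h(W)+\tfrac12(d_1+d_2)\log D.
\]
\end{proposition}

\begin{proof}
Let $V$ be the divisor of the natural map $\lambda_1\to\mu_1$, and let $V'$ be the divisor of the map $\mu_1\to\lambda_1$ induced by $\iota(\theta)-\theta'$. Then $V+V'=\dv(\sqrt D)$. The first map is an isometry on the complex fibers, so
\[
\widetilde h(W)-h(W)=(\lambda_1+\mu_1)\cdot V=d_1\log D-(\lambda_1+\mu_1)\cdot V'.
\]

We claim that $\omega\cdot V'=0$. At a geometric point of $V'$, with residue field $k$, we have $\co\otimes k=k[\epsilon]/(\epsilon^2)$ and $\epsilon H=0$. A semi-abelian surface with an action of $\co$ is either a torus or an abelian surface. For a torus $H$ is free over $\co\otimes k$, so our fiber is an abelian surface. Its de Rham cohomology $H^1$ is free of rank two over $\co\otimes k$, by \cite[Lemme 1.3]{Rap}, and therefore $H=\epsilon H^1$. The image of Frobenius is a Frobenius twist of $H^1/H$. It is thus a plane killed by $\epsilon$, and so it equals $H$. This means that the fiber is superspecial. There are only finitely many superspecial surfaces with a polarization of given degree in each characteristic, and the claim follows.

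On the scheme $V$ the subbundles $\lambda_1$ and $\lambda_2$ coincide. Using $\mu_1=\omega-\lambda_2$, we obtain
\[
(\lambda_1+\mu_1)\cdot V'=(\lambda_1-\lambda_2)\cdot V'=(\lambda_1-\lambda_2)\cdot(V+V')=\tfrac12(d_1-d_2)\log D.\qedhere
\]
\end{proof}

\section{The Hilbert modular surface}\label{s:surface}

\subsection{The complex surface}

The orbifold $X_0=\SL_2(\co)\backslash\HH^2$ parametrizes the abelian surfaces
\[
A_z=\C^2/\{(xz_1+y,\,x'z_2+y'):x,y\in\co\}.
\]
Write $z_j=x_j+iy_j$, and let $u_1,u_2$ be the coordinates on $\C^2$. For the polarization given by the trace form, \eqref{metric} becomes
\begin{equation}\label{explicit}
\|2\pi i\,du_j\|^2=4\pi\sqrt D\,y_j .
\end{equation}
In particular $c_1(\widehat\lambda_j)=dx_j\,dy_j/(4\pi y_j^2)$, and this form has square zero.

Let $X\to X_0$ be the principal congruence cover of level $3$. Let $\overline X$ be a smooth projective toroidal compactification whose boundary $B=\bigcup B_j$ has simple normal crossings. We recall the following facts from \cite{vdG} and \cite{Mum}.
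\begin{enumerate}
\item The irregularity of $\overline X$ is zero, so $\Pic(\overline X)_\Q$ embeds in $H^2(\overline X,\Q)$.
\item The $B_j$ are rational curves with negative definite intersection matrix, and $\lambda_1$ and $\lambda_2$ have degree zero on each of them. The class $\omega-\sum\epsilon_jB_j$ is ample for suitable $\epsilon_j>0$.
\item The metrics on the $\lambda_j$ are good. Their Chern forms, extended by zero, are closed currents representing the classes $\lambda_j$.
\end{enumerate}
Thus $\lambda_1^2=\lambda_2^2=0$ on $\overline X$. We put $v=\lambda_1\cdot\lambda_2>0$, so that $\omega^2=2v$.

\subsection{The integral model}\label{ss:model}

By Rapoport \cite{Rap} and Deligne--Pappas \cite{DP}, a toroidal compactification of $X_0$ extends to a proper flat stack over $\Z$ with geometrically irreducible fibers. This stack carries a semi-abelian scheme with an action of $\co$. Outside a finite set of closed points, its Hodge bundle $H$ is locally free of rank one over the tensor product of $\co$ with the structure sheaf.

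Extend scalars to $\co$. Outside the same finite set, $\lambda_1=(\iota(\theta)-\theta')H$ is a subbundle of $H$. Take the closure of the corresponding section of the bundle of lines in $H$, and let $\mathcal X_0$ be its coarse space. Then $\lambda_1$ and $\mu_2$ are $\Q$-line bundles on $\mathcal X_0$. The geometric fibers of $\mathcal X_0$ have pure dimension two, and the preimage of the finite set has dimension at most one. Hence these fibers are still irreducible.

We take $\overline X$ to dominate the compactification of $X_0$, and we only use projective models of $\overline X$ that map to $\mathcal X_0$.

\begin{proposition}\label{prop:forms}
For $L\in\Pic(\overline X)_\Q$, choose an extension to a model and a good metric. The quantities
\[
\Lambda(L)=\widehat L\cdot\widehat\lambda_1^2,\qquad
\widetilde\Lambda(L)=\widehat L\cdot\widehat\mu_2^2,\qquad
\Lambda_\infty(L)=[L,\lambda_1,\lambda_1]
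\]
do not depend on these choices. If $C\not\subset B$ is an irreducible curve over $\Qb$, then the family over the normalization of $C\cap X$ satisfies
\[
h(C)=\Lambda(C),\qquad h_\infty(C)=\Lambda_\infty(C),
\]
and $\widetilde\Lambda(C)$ is the invariant $\widetilde h$ of the conjugate family.
\end{proposition}

\begin{proof}
By flatness, $\lambda_1^2$ has degree zero on each fiber of $\mathcal X_0$. Since the fibers are irreducible, the projection formula shows that $\lambda_1^2$ has degree zero on every vertical prime divisor of our model. Two extensions of $L$ differ by a vertical divisor on a common model, so the extension does not matter.

Now apply \eqref{induction} to a section of $L$. The integral vanishes because $c_1(\widehat\lambda_1)^2=0$, so the metric does not matter. If the horizontal part of the divisor of the section is $C$, what remains is $h(C)$. The proofs for $\widetilde\Lambda$ and $\Lambda_\infty$ are the same.
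\end{proof}

\subsection{Hecke correspondences}

Throughout, $\varpi\in\co$ denotes a totally positive element whose norm $\ell>3$ is a split prime. There are such elements of arbitrarily large norm. The matrix $\mathrm{diag}(\varpi,1)$ defines a correspondence $T_\varpi$ on $X$ of degree $\ell+1$, which relates $(\varpi)$-isogenous surfaces. For a curve $C\not\subset B$, we write $T_\varpi C$ for the closure in $\overline X$ of the image of the cycle $C\cap X$.

\begin{lemma}\label{lem:equi}
Put $d_j=\lambda_j\cdot C$. As $\ell\to\infty$ we have
\[
\frac{T_\varpi C}{\ell+1}\longrightarrow\frac{d_2\lambda_1+d_1\lambda_2}{v}
\qquad\text{in }H^2(\overline X,\R).
\]
\end{lemma}

\begin{proof}
The cycles $C_\varpi=T_\varpi C/(\ell+1)$ satisfy $\lambda_j\cdot C_\varpi=d_j$ and $B_j\cdot C_\varpi\ge0$. Their degrees with respect to the ample class $\omega-\sum\epsilon_jB_j$ are therefore bounded. It suffices to find the class of any weak limit $T$ of their currents of integration.

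Let $\xi$ be a smooth $(1,1)$-form on $X$ with compact support. Its coefficients in the invariant frame are functions on a congruence quotient of $\SL_2(\R)^2$. By the equidistribution of Hecke points \cite{COU}, the normalized Hecke averages of $\xi$ converge pointwise to the orthogonal projection of $\xi$ onto the invariant forms. These averages are uniformly bounded in the invariant metric, and $C\cap X$ has finite invariant area. By dominated convergence, $T|_X$ is a linear combination of $c_1(\widehat\lambda_1)$ and $c_1(\widehat\lambda_2)$.

The part of the closed positive current $T$ carried by $B$ is an effective real divisor $M=\sum m_jB_j$. As $\lambda_1$ and $\lambda_2$ are orthogonal to the boundary, we have $M\cdot B_j=T\cdot B_j\ge0$ for all $j$. Thus $M^2\ge0$, and negative definiteness forces $M=0$. The class of $T$ therefore lies in the span of $\lambda_1$ and $\lambda_2$, where it is determined by $T\cdot\lambda_j=d_j$.
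\end{proof}

\begin{proposition}\label{prop:linear}
Set $a=\Lambda(\lambda_2)/v$ and $b=\Lambda(\lambda_1)/v$. Every family satisfies
\[
h(W)=ad_1+bd_2\qquad\text{and}\qquad h_\infty(W)\equiv h(W)\pmod\LL.
\]
\end{proposition}

\begin{proof}
First take a curve $C$ in $\overline X$. By Propositions \ref{prop:isogeny} and \ref{prop:forms}, the classes $C-T_\varpi C/(\ell+1)$ lie in the $\Q$-subspace
\[
N=\ker\Lambda\cap\ker\Lambda_\infty\subset\Pic(\overline X)_\Q.
\]
Their limit $C-(d_2\lambda_1+d_1\lambda_2)/v$ lies in $N\otimes\R$. It is a rational class, so it lies in $N$. Hence
\begin{equation}\label{linear}
h=ad_1+bd_2,\qquad h_\infty=a_\infty d_1+b_\infty d_2,
\end{equation}
where $a_\infty=\Lambda_\infty(\lambda_2)/v$ and $b_\infty=\Lambda_\infty(\lambda_1)/v$.

Now take any family. An $\fl$-isogeny changes the narrow ideal class of the polarization module by $\fl^{\pm1}$, and every narrow class contains a split prime. After a finite cover and such an isogeny, the family is pulled back from a map $W\to X$. If this map is constant, all the invariants vanish. Otherwise they are a common multiple of the invariants of its image. So \eqref{linear} holds for all families.

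Finally, let $\sigma$ be an automorphism of $\Qb$. The bundle $\lambda_1^\sigma$ is the first eigenbundle of either $A^\sigma\to W^\sigma$ or its conjugate family, and the degrees $d_1,d_2$ of that family are the original ones. By \eqref{linear}, the local symbols $[\lambda_1^\sigma,\lambda_1^\sigma]$ are all equal to $h_\infty(W)$. Their average is the class of $h(W)$.
\end{proof}

\begin{corollary}\label{cor:cube}
On $\overline X$ we have $\widehat\omega^3=2v\,(3a+b+\log D)$.
\end{corollary}

\begin{proof}
Apply Propositions \ref{prop:ramified} and \ref{prop:linear} to conjugate families. This gives
\[
\widetilde\Lambda(C)=(a+\tfrac12\log D)\,\lambda_2\cdot C+(b+\tfrac12\log D)\,\lambda_1\cdot C
\]
for all curves $C\not\subset B$, and such curves span $\Pic(\overline X)_\Q$. Now expand
\[
\widehat\omega^3=(\widehat\lambda_1+\widehat\mu_2)^3=\Lambda(\lambda_1+3\lambda_2)+\widetilde\Lambda(3\lambda_1+\lambda_2).\qedhere
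\]
\end{proof}

\section{The arithmetic volume}\label{s:volume}

In this section we determine $a$ and $b$. Abbreviate
\[
\kappa=-\zz-\frac12 .
\]
Let $\lambda_E$ be the Hodge bundle of the universal elliptic curve $E$ over a modular curve, with $\|2\pi i\,du\|^2=4\pi\,\mathrm{Im}(\tau)$. The theorem of Bost and K\"uhn \cite{Kuhn} states that
\begin{equation}\label{kuhn}
\widehat\lambda_E^2=\kappa\cdot\deg\lambda_E .
\end{equation}

\subsection{Special divisors}

\begin{proposition}\label{prop:diagonal}
We have $a+b=\kappa-\frac12\log D$.
\end{proposition}

\begin{proof}
Over the diagonal $z_1=z_2$ the family is $E\otimes\co$, with Hodge bundle $\lambda_E\otimes\mathrm{Hom}_\Z(\co,\co_K)$. The inclusion $\co\to\co_K$ is a primitive vector of the second factor. Thus $du\mapsto du_1$ is an isomorphism $\lambda_E\cong\lambda_1$ on the integral model. By \eqref{explicit} it multiplies norms by $D^{1/4}$. The claim follows from \eqref{kuhn} and Proposition \ref{prop:linear}, since $d_1=d_2=\deg\lambda_E$.
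\end{proof}

Let $M$ be the lattice of triples $x=(m,m^*,\nu)\in\Z\times\Z\times\co$, with quadratic form $Q(x)=mm^*-\nu\nu'$. Its dual is obtained by allowing $\nu\in\fd^{-1}$. Put
\[
x(z)=mz_1z_2+\nu z_1+\nu'z_2+m^*.
\]
For $\varpi$ as before, set $\nu_\varpi=-\varpi/\sqrt D$, and let $S_\varpi$ be the set of $x$ in the dual lattice with $\nu\in\nu_\varpi+\co$ and $Q(x)=\ell/D$. As $2\nu_\varpi\notin\co$, this set contains at most one of $\pm x$. The curves $x(z)=0$ with $x\in S_\varpi$ therefore define a reduced divisor $Z_\varpi$ on $X$. It is a part of the Hirzebruch--Zagier divisor of index $\ell$. We use the same notation for its closure.

\begin{lemma}\label{lem:special}
The divisor $Z_\varpi$ is contained in $T_\varpi\Delta$, where $\Delta\subset X$ is the preimage of the diagonal curve in $X_0$. Moreover
\[
\frac{(\widehat\omega^2\mid Z_\varpi)}{\omega\cdot Z_\varpi}=2\kappa+\frac{\ell-1}{2(\ell+1)}\log\ell .
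\]
\end{lemma}

\begin{proof}
For $x\in S_\varpi$, the equation $x(z)=0$ reads $z_2=Jz_1$, where
\[
J=\sqrt D\begin{pmatrix}-\nu&-m^*\\ m&\nu'\end{pmatrix}\in M_2(\co).
\]
Writing $\dagger$ for the adjugate, we have $\det J=\ell$, $J'=J^\dagger$, and $J\equiv\varpi\pmod\fd$. Choose $R\in M_2(\co)$ of determinant $\varpi$ whose image is the kernel of $J$ modulo $\varpi$. Then $JR\equiv0\pmod\varpi$, and hence $R'^\dagger J\equiv0\pmod{\varpi'}$. Thus $J_1=\ell^{-1}R'^\dagger JR$ lies in $\SL_2(\co)$, and it satisfies $J_1'=J_1^{-1}$ and $J_1\equiv1\pmod\fd$.

The map $w\mapsto\widetilde w=J_1^{-1}w'$ is an antilinear involution of $\co^2$, with $\widetilde w\equiv w\pmod\fd$. The identity
\[
w=\frac{\theta\widetilde w-\theta'w}{\sqrt D}+\theta\cdot\frac{w-\widetilde w}{\sqrt D}
\]
shows that its fixed vectors generate $\co^2$. A basis of fixed vectors gives $J_1=\gamma'\gamma^{-1}$ with $\gamma\in\mathrm{GL}_2(\co)$. The determinant of $\gamma$ is a rational unit, and we may take it to be $1$. The curve $x(z)=0$ is then the translate of the diagonal by $R\gamma$. This proves the first claim.

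It follows that on each component the family is $(E\otimes\co)/G$, where $G$ is a subgroup of order $\ell$ in $(E\otimes\co)[\varpi]\cong E[\ell]$. For a suitable $\Z$-basis of $\co$ this quotient is $E^\flat\times E$, with $E^\flat=E/G$. Hence $\widehat\omega=\widehat\lambda_E+\widehat\lambda_{E^\flat}$.

Put $d=\deg\lambda_E$, and repeat the proof of Proposition \ref{prop:isogeny} for $E\to E^\flat$. Now $V+V'=\dv(\ell)$, and norms are multiplied by $\ell^{1/2}$. So again $\widehat\lambda_E-\widehat\lambda_{E^\flat}$ is numerically $\frac12(V-V')$, and the two degrees called $x$ and $y$ there are both $d\log\ell/(\ell+1)$. This gives
\[
(\widehat\lambda_E-\widehat\lambda_{E^\flat})^2=-\frac{\ell-1}{\ell+1}\,d\log\ell .
\]
The second claim now follows from \eqref{kuhn} and the parallelogram law.
\end{proof}

\subsection{Green functions}

Let $\mathcal Q_{s-1}$ be the Legendre function of the second kind. For $\mathrm{Re}(s)>1$, define
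\[
\Phi_\varpi(z,s)=\sum_{x\in S_\varpi}\mathcal Q_{s-1}\Big(1+\frac{|x(z)|^2}{2Q(x)y_1y_2}\Big).
\]
The argument of $\mathcal Q_{s-1}$ is the hyperbolic cosine of the distance from $z_2$ to $Jz_1$. Up to normalization this is Bruinier's Green function \cite{Br}; see \cite[\S4]{BK} for general lattices. It continues meromorphically to a neighborhood of $s=1$, where it has a simple pole with constant residue:
\[
\Phi_\varpi(z,s)=\frac{e_\varpi}{s-1}+\Phi_\varpi(z)+O(s-1).
\]
The function $\Phi_\varpi$ is integrable, and this expansion may be integrated over $X$ term by term.

The integral of $\mathcal Q_{s-1}(\cosh d(\cdot,w))$ over $\HH$ is $2\pi/(s(s-1))$. Unfolding shows that $\Phi_\varpi(\cdot,s)$ has mean value $e_\varpi/(s(s-1))$, where
\begin{equation}\label{residue}
e_\varpi=2\pi\,\frac{\vol(Z_\varpi)}{\vol(X)}=\frac{\omega\cdot Z_\varpi}{4v}.
\end{equation}
Here the volume of $Z_\varpi$ is measured by $dx_1dy_1/y_1^2$. In particular $\Phi_\varpi$ has mean value $-e_\varpi$.

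\begin{proposition}\label{prop:constant}
For $y_1y_2>\ell/D$, the average of $\Phi_\varpi$ over $(x_1,x_2)\in\R^2/\co$ is the sum of a homogeneous function of degree one in $(y_1,y_2)$ and
\[
e_\varpi\Big(\frac{\ell-1}{\ell+1}\log\ell+2\lz+\log D-\log(16\pi^2y_1y_2)\Big).
\]
\end{proposition}

\begin{proof}
We use the classical formula
\[
\int_\R\mathcal Q_{s-1}\big(\cosh d(t+iy,w)\big)\,dt=\frac{2\pi}{2s-1}\,y^{1-s}\,\mathrm{Im}(w)^s\qquad(y\ge\mathrm{Im}(w)).
\]
The terms with $m=0$ contribute the sum over $\nu$ of
\[
\frac{2\pi}{2s-1}\max(|\nu|y_1,|\nu'|y_2)^{1-s}\min(|\nu|y_1,|\nu'|y_2)^s .
\]
This sum converges near $s=1$, and is homogeneous of degree one.

For $m\ne0$ we have $x(z)=m(z_1+\nu'/m)(z_2+\nu/m)+Q(x)/m$. Unfold the translations, and integrate first in $x_2$ and then in $x_1$. The total contribution of these terms is $\varphi(s)(y_1y_2)^{1-s}$, where
\[
\varphi(s)=\frac{4\pi^{3/2}\,\Gamma(s-\frac12)}{\sqrt D\,(2s-1)\Gamma(s)}\Big(\frac\ell D\Big)^s\sum_{m\ge1}\frac{N(m)}{m^{2s}},
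\]
and $N(m)$ is the number of zeros in $\co/m\co$ of the integral polynomial
\[
f(\xi)=(\nu_\varpi+\xi)(\nu_\varpi+\xi)'+\ell/D=\Tr(\nu_\varpi'\xi)+\xi\xi'.
\]

The function $N$ is multiplicative. If $p\nmid\ell D$ then $N(p^k)=p^{k-1}(p-\chi(p))$. At $\ell$ we have $N(\ell)=2\ell-1$, and $N(\ell^k)=2\ell^{k-1}(\ell-1)$ for $k\ge2$. Suppose that $p\co=\mathfrak p^2$. For $\xi_0\in\mathfrak p$ we have
\[
f(\xi+\xi_0)\equiv f(\xi)+\Tr(\nu_\varpi'\xi_0)\pmod p.
\]
The last term is a nonzero linear form on $\mathfrak p/p\co$, because $\nu_\varpi$ generates $\fd^{-1}$ at $p$. So $f$ has exactly $p$ zeros modulo $p$, all of them smooth, and $N(p^k)=p^k$. This includes the case $p=2$. Altogether
\[
\sum_{m\ge1}\frac{N(m)}{m^{2s}}=\frac{\zeta(2s-1)\,(1+\ell^{1-2s})}{L(2s,\chi)}.
\]

The residue of $\varphi$ at $s=1$ is $e_\varpi$. The logarithmic derivative of $(s-1)\varphi(s)$ at $s=1$ is
\[
2\gamma_0-2-2\log2-\log D+\frac{\ell-1}{\ell+1}\log\ell-2\frac{L'(2,\chi)}{L(2,\chi)},
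\]
where $\gamma_0$ is Euler's constant. To conclude, substitute the consequence
\[
\frac{L'(2,\chi)}{L(2,\chi)}+\lz=\log(2\pi)+\gamma_0-1-\log D
\]
of the functional equation.
\end{proof}

\subsection{Borcherds products}

We recall what we need from \cite[Theorem 13.3]{Bo1} and \cite[Theorem 3.1]{Bo2}. Consider the finite-dimensional space of cusp forms of weight two for the Weil representation of $M$. It has a basis with rational coefficients \cite{McG}. Let $\mathbf a_\varpi$ be the linear form on this space given by the coefficient of index $(\ell/D,\nu_\varpi)$.

Suppose that $\sum c_\varpi\mathbf a_\varpi=0$ is a finite relation with rational coefficients. After multiplying the $c_\varpi$ by a positive integer, there is a meromorphic modular form $\Psi$ for $\SL_2(\co)$, of some parallel weight $k$, with the following properties.
\begin{enumerate}
\item The divisor of $\Psi$ on $X$ is $\sum c_\varpi Z_\varpi$.
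\item Near the cusp $\infty$, in a Weyl chamber, $\Psi$ is a monomial times a product of integer powers of factors $1-e^{2\pi i\Tr(\nu z)}$, with $\nu$ positive on the chamber.
\item The function $\log\|\Psi\|+\sum c_\varpi\Phi_\varpi$ is constant \cite{Br, BK}.
\end{enumerate}
We view $\Psi$ as a section of $\omega^k$, using the integral generator $(2\pi i)^2du_1du_2/\sqrt D$ at the cusp. Thus $\|\Psi\|^2=|\Psi|^2(16\pi^2y_1y_2)^k$.

\begin{theorem}\label{thm:volume}
For every real quadratic field,
\[
\frac{\widehat\omega^3}{2v}=2\kappa-\frac12-\lz-\frac12\log D.
\]
\end{theorem}

\begin{proof}
Call the right side $I$, and let $\Psi$ be as above. By (ii), the average of $\log|\Psi|$ over $\R^2/\co$ is a linear function of $(y_1,y_2)$ far out in the Weyl chamber. Comparing with Proposition \ref{prop:constant} shows that $k=2\sum c_\varpi e_\varpi$, and determines the constant in (iii). We find that the mean value of $-\log\|\Psi\|$ on $X$ is
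\begin{equation}\label{mean}
-\sum c_\varpi e_\varpi\Big(1+\frac{\ell-1}{\ell+1}\log\ell+2\lz+\log D\Big).
\end{equation}
This is a case of the formulas of Kudla \cite{Kud} and Bruinier--K\"uhn \cite{BK}.

In a toroidal chart whose cone lies in the Weyl chamber, (ii) expresses $\Psi$ as a monomial times a unit in a power series ring over $\Z$. By the $q$-expansion principle \cite{Rap}, $\Psi$ is defined over $\Q$. Since the fibers of $\mathcal X_0$ are irreducible, its divisor on $\mathcal X_0$ has no vertical component. Any vertical component on a model of $\overline X$ is therefore contracted in $\mathcal X_0$, and $\omega^2$ has degree zero on it.

Let $n_j$ be the order of $\Psi$ along $B_j$. Fix, once and for all, metrized line bundles extending the line bundles of the $B_j$. Apply \eqref{induction} to $\Psi$, viewed as a section of $\omega^k(-\sum n_jB_j)$. Insert Lemma \ref{lem:special}, \eqref{residue}, and \eqref{mean}. The terms involving $\log\ell$ cancel, leaving
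\begin{equation}\label{approx}
k\cdot\frac{\widehat\omega^3}{2v}=kI+O\Big(\sum|n_j|\Big),
\end{equation}
with an implied constant independent of $\Psi$.

It remains to choose $\Psi$ so that the $n_j/k$ are small. Pick $\varpi_1,\dots,\varpi_r$ such that the $\mathbf a_{\varpi_i}$ are a basis for the span of all the $\mathbf a_\varpi$. Write $\mathbf a_\varpi=\sum c_i\mathbf a_{\varpi_i}$. The $c_i$ are rational, and Rankin's bound for the coefficients of cusp forms gives $c_i=o(\ell)$. Apply the above to the divisor $Z_\varpi-\sum c_iZ_{\varpi_i}$, and divide $k$ and the $n_j$ by the integer used to clear denominators. The residue of $\varphi$ shows that $e_\varpi$ is a fixed positive multiple of $\ell+1$, so $k\gg\ell$. In $\Pic(\overline X)_\Q$ we have
\[
k\omega=Z_\varpi-\sum c_iZ_{\varpi_i}+\sum n_jB_j.
\]
Lemmas \ref{lem:equi} and \ref{lem:special} give $0\le Z_\varpi\cdot B_j\le T_\varpi\Delta\cdot B_j=o(\ell)$. As $\omega\cdot B_j=0$ and the intersection matrix of the $B_j$ is invertible, it follows that $n_j=o(\ell)$. Now divide \eqref{approx} by $k$ and let $\ell\to\infty$.
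\end{proof}

\subsection{The height formula}

\begin{theorem}\label{thm:height}
Every family satisfies
\[
h(W)=-\frac{d_1}{2}\,(1+\log D)-\frac{d_1+d_2}{2}\cdot\zz-\frac{d_1-d_2}{2}\cdot\lz,
\]
and $h_\infty(W)$ is the class of this number modulo $\LL$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:diagonal}, Corollary \ref{cor:cube}, and Theorem \ref{thm:volume} give
\[
a+b=\kappa-\frac12\log D,\qquad 3a+b=2\kappa-\frac12-\lz-\frac32\log D.
\]
Therefore
\[
a=-\frac12\Big(1+\log D+\zz+\lz\Big),\qquad b=-\frac12\Big(\zz-\lz\Big).
\]
Substitute these values in Proposition \ref{prop:linear}.
\end{proof}

The Jacobians over $W_D$ carry an action of $\co$, and $d_2=d_1/3$ on each component \cite{Bain}. This gives the second formula of Theorem \ref{thm:B}.

\section{Teichm\"uller curves}\label{s:teich}

Let $\Gamma$, $Y$, $g$, $n$, and $\rho$ be as in the introduction. Put $c=2g-2+n$ and
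\[
\beta=(1+\rho)\zz+(1-\rho)\lz.
\]

\subsection{The hyperbolic metric}

Let $\mathcal K$ be the bundle of differentials on $\overline Y$ with simple poles at the cusps, metrized by $\|d\tau\|=2\,\mathrm{Im}(\tau)$. Rescaling this metric by an algebraic constant does not affect the local symbol $[\mathcal K,\mathcal K]$.

\begin{proposition}\label{prop:hyperbolic}
We have $[\mathcal K,\mathcal K]\equiv-c\,(1+\beta)\pmod\LL$.
\end{proposition}

\begin{proof}
Both sides are multiplied by the degree when $Y$ is replaced by a finite \'etale cover. By \cite{Mo1}, after such a replacement the Jacobian has an isogeny factor $A\to Y$ with real multiplication by $F$, and the eigenspace in its cohomology containing $\lambda_1$ is the uniformizing variation of Hodge structure of $Y$. The factor is defined over $\Qb$, since the family of Jacobians is. After a further cover and an isogeny, we may assume that $A$ is pulled back from $X$. The period $z_1$ is then a uniformizing coordinate $\tau$ on the universal cover of $Y$.

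The Kodaira--Spencer map is therefore an isomorphism
\[
\lambda_1^{\otimes2}\cong\mathcal K
\]
on $\overline Y$, defined over $\Qb$. It sends $(2\pi i\,du_1)^2$ to a constant algebraic multiple of $2\pi i\,d\tau$. By \eqref{explicit} it is an isometry up to an algebraic constant. Hence $d_1=c/2$, $d_2=\rho c/2$, and $[\mathcal K,\mathcal K]=4h_\infty(Y)$. Now apply Theorem \ref{thm:height}.
\end{proof}

\subsection{The Riemann--Roch isometry}

Freixas i Montplet \cite[Theorem A and \S6]{Fr} proved that the Mumford isomorphism for pointed curves, which is defined over $\Z$, becomes an isometry after an explicit rescaling. The metrics involved are the Quillen metric built from $Z'_\Gamma(1)$, the metric $\|dq\|=1$ on the cotangent line at each cusp, and the metric on $\langle\mathcal K,\mathcal K\rangle$ induced by the hyperbolic metric. Evaluating the isometry on sections defined over $\Qb$ gives the following statement, valid for any punctured hyperbolic curve over $\Qb$.

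\begin{theorem}[Freixas i Montplet]\label{thm:RR}
Set
\[
E(g,n)=2^{(g+2-n)/3}\pi^{-n/2}\exp\Big(c\,\big(2\zeta'(-1)-\tfrac14+\tfrac12\log2\pi\big)\Big).
\]
Then, modulo $\LL$,
\[
6\log\frac{E(g,n)\,Z'_\Gamma(1)}{(2\pi)^{-g}\,\Omega_\Gamma}-\sum_P\log r_P\equiv[\mathcal K,\mathcal K]+c\kappa .
\]
\end{theorem}

\subsection{The main result}

\begin{theorem}\label{thm:selberg}
If $\Gamma$ is a torsion-free subgroup of finite index in a Veech group with trace field $F$, then
\[
Z_\Gamma'(1)\sim\pi^{1-2g}\,\Omega_\Gamma\prod_P r_P^{1/6}\cdot e^{-c\beta/6}.
\]
\end{theorem}

\begin{proof}
As $\kappa=12\zeta'(-1)-\frac12$, we have
\[
6\log E(g,n)\equiv c(\kappa-1)+6(g-1)\log\pi\pmod\LL.
\]
Insert this and Proposition \ref{prop:hyperbolic} into Theorem \ref{thm:RR}. The terms $c(\kappa-1)$ cancel, and we are left with
\[
6\log Z'_\Gamma(1)\equiv6(1-2g)\log\pi+6\log\Omega_\Gamma+\sum_P\log r_P-c\beta\pmod\LL.\qedhere
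\]
\end{proof}

\begin{remark}\label{rem:cusp}
The constants $r_P$ are of an elementary nature, as was observed by M\"oller and Zagier \cite{MZ}. Passing to a cover, we may suppose that $Y$ maps to $X$. The toroidal coordinates $e^{2\pi i\Tr(\nu z)}$ at $P$ are Laurent series in $t$ with algebraic coefficients. Take two independent values of $\nu$, with leading coefficients $t_1$ and $t_2$, and solve for $z_1$. This gives
\[
2\pi iz_1=w\,(\log t+w_1\log t_1+w_2\log t_2)+o(1)
\]
with $w,w_1,w_2\in F$, where $w$ is the width of the cusp. Hence $r_P=|t_1|^{-w_1}|t_2|^{-w_2}$.
\end{remark}

\begin{remark}
The curve $W_{13}$ is a sphere with three cusps and one orbifold point, of order two \cite{Muk}. Its double cover branched at the orbifold point and one cusp is a five-punctured sphere $\Gamma\backslash\HH$. The group $\Gamma$ is not arithmetic. It is not commensurable with a triangle group either, since $\Q(\sqrt{13})$ is not the invariant trace field of a non-cocompact triangle group. Here $L(-1,\chi)=-2$, and Theorem \ref{thm:selberg} reads
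\[
Z'_\Gamma(1)\sim\pi\prod_Pr_P^{1/6}\cdot\exp\Big(8\zeta'(-1)+\frac16L'(-1,\chi)\Big).
\]
\end{remark}

\end{document}
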